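\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cqd}{\hfill $\Box$\medskip}
\newcommand{\proof}{\noindent{\bf Proof: }}
\newcommand{\id}{\mathrm{Id}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\Zz}{\mathbb{Z}}

\begin{document}

\title{\bf Renormalisation of cocycles on $\Tt^2$ and a smooth quasi-periodic counterexample to the Schr\"odinger conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We renormalise smooth Schr\"odinger cocycles over translations of $\Tt^2$ near a rational frequency.
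Repeating this step gives arbitrarily small $C^\infty$ quasi-periodic potentials whose absolutely continuous spectrum fills most of $[-2,2]$, although the transfer matrices are unbounded at almost every energy.
So the Schr\"odinger conjecture, which holds for smooth potentials with one frequency, is false with two.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A renormalisation step is constructed for the transfer matrices of the operators
$$
(H_xu)(n)=u(n+1)+u(n-1)+V(x+n\alpha)\,u(n)
$$
on $\ell^2(\Zz)$, where $x\in\Tt^d=\Rr^d/\Zz^d$ and $V$ is smooth.
Its purpose is to decide the {\it Schr\"odinger conjecture} for such operators.
The conjecture (see \cite{MMG,Avila}) asserts that the solutions of $H_xu=Eu$ are bounded for almost every $E$ in the essential support of the absolutely continuous spectrum.

Avila \cite{Avila} disproved it for general ergodic potentials.
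Marx and Jitomirskaya \cite{MJ} pointed out that it remained open for smooth quasi-periodic ones, and all the results we know in that setting are positive.
For $d=1$ it was proved by Avila and Krikorian \cite{AK} for almost every $\alpha$.
It was then proved for every irrational $\alpha$ by Avila, Fayad and Krikorian \cite{AFK} in the analytic class, by Cheng, Ge, You and Zhou \cite{CGYZ} in ultradifferentiable classes, and by Argentieri and Fayad \cite{AF} in $C^\infty$.
For any $d$ it follows from KAM theory if $\alpha$ is diophantine and $V$ is small \cite{Eliasson,CG}.

We prove that the conjecture is false for $C^\infty$ potentials as soon as $d=2$, and that it can fail at almost every energy.
In our examples $V$ is arbitrarily small and the essential support of the absolutely continuous spectrum has measure close to $4$.
Yet, for almost every phase and almost every energy in that support, no non-zero solution is bounded.

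The method resembles the renormalisation of vector fields on $\Tt^2$ by Lopes Dias \cite{LD}, which builds on Koch \cite{Koch}.
One step of that scheme removes the terms that are far from resonance, by a change of coordinates free of small divisors, and rescales space and time according to a rational approximation of the frequency.
Everything shrinks except for one constant mode, which changes the winding ratio and is expanded.
We apply two analogous operations to a cocycle.
With two frequencies one angle can be made much slower than the other, and the expanding constant becomes a function of the slow angle.
A tiny change in $V$ then sweeps the renormalised rotation angle across an interval of fixed length.
In this way a resonance, which by smoothness would affect a negligible set of energies, is spread over a fixed proportion of them.

The effect of one step is to lose a set of energies of measure $O(\delta)$, while the logarithm of the bound on the solutions grows on average by a multiple of $\delta\log(1/\delta)$.
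The idea of accumulating such gains along a sequence of slowly deformed periodic potentials is due to Avila \cite{Avila}.
What is new here is that they are produced on a fixed torus, by perturbations as small as we like in $C^r$.
The elimination lemma is a version of the conjugation trick of \cite{FK,AFK,AF}, the crossing of the resonance is a discrete Landau--Zener problem \cite{Zener}, and the limit is taken in the manner of Anosov and Katok \cite{AnK}.
Avila and Jitomirskaya have announced two-frequency examples in which the absolutely continuous spectrum disappears altogether, whereas here it has to be preserved.

\medskip

Section \ref{sec:scale} describes the change of scale, and Section \ref{sec:space} the periodic cocycles to which it is applied.
The renormalisation step is in Section \ref{sec:step}, except for one estimate that is left to Section \ref{sec:passage}.
Its effect on the set of energies is measured in Section \ref{sec:growth}.
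The main theorem is stated in Section \ref{sec:limit} and proved in Section \ref{sec:proof}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Change of Scale near a Rational Frequency}\label{sec:scale}

A {\it resonance} of $\beta\in\Rr^2$ is a non-zero $k\in\Zz^2$ with $k\cdot\beta\in\Zz$. We write $|k|=\max|k_i|$.
If $n\beta\in\Zz^2$ and $f$ is a smooth function on $\Tt^2$ with Fourier coefficients $f_k$, then
\begin{equation}\label{orbit sum}
\sum_{j=0}^{n-1}f(x+j\beta)=n\int_{\Tt^2} f+n\sum_{k\text{ resonance of }\beta}f_ke^{2\pi ik\cdot x}.
\end{equation}

Let $\alpha\in\Qq^2$ have period $q$, the least positive integer with $q\alpha\in\Zz^2$. Fix an integer $r\geq2$.
For a large multiple $Q$ of $q$, put
$$
P=Q^{r+1},\qquad T=P^{2r+2},\qquad L=PQT,
$$
$$
\bar\alpha=\alpha+\left(\frac1Q,\frac1P\right),\qquad
\alpha'=\bar\alpha+\left(\frac1L,0\right).
$$

\begin{lemma}\label{lattice}
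\begin{enumerate}
\item[(a)] $P\bar\alpha\in\Zz^2$, and the resonances of $\bar\alpha$ satisfy $|k|\geq Q/q$.
\item[(b)] Each orbit of $x\mapsto x+\alpha'$ enters the band $\Tt\times[-\frac1{2P},\frac1{2P})$ exactly once every $P$ steps. In the coordinates $x=(t/Q,y)$, the return map is $(t,y)\mapsto(t+1/T,y)$. The period of $\alpha'$ is $L$.
\item[(c)] The resonances of $\alpha'$ satisfy $|k|\geq P$.
\end{enumerate}
\end{lemma}

\proof
If $k\cdot\bar\alpha\in\Zz$, multiplication by $Q$ shows that $P/Q$ divides $k_2$. If moreover $k_2=0$, multiplication by $q$ shows that $Q/q$ divides $k_1$. This gives (a).

The integer $P\alpha_2$ is a multiple of $Q$, so $P\alpha_2'=P\alpha_2+1$ is coprime to $P$. Also, $P\alpha'\equiv(1/(QT),0)$ modulo $\Zz^2$. These two facts give (b).
They also show that $QT$ divides $k_1$ for any resonance $k$ of $\alpha'$, and that $P$ divides $k_2$ if $k_1=0$.
\cqd

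By (c) and (\ref{orbit sum}), the orbits of $\alpha'$ become dense in $\Tt^2$ as $Q\to\infty$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Space of Periodic Cocycles}\label{sec:space}

We identify $\Rr^2$ with $\Cc$ and write a real $2\times2$ matrix as
$$
Gv=G^+v+G^-\bar v,\qquad G^\pm\in\Cc.
$$
Then $\|G\|=|G^+|+|G^-|$, $\tr G=2\re G^+$ and $\det G=|G^+|^2-|G^-|^2$.
The rotation $R_\varphi$ is multiplication by $e^{i\varphi}$. Replacing $G$ by $R_\varphi^{-1}GR_\varphi$ preserves $G^+$ and multiplies $G^-$ by $e^{-2i\varphi}$.

The group $SL(2,\Rr)$ also acts by M\"obius maps on the upper half-plane $\Hh$, whose hyperbolic distance is denoted by $d$. One has $d(i,G\cdot i)=2\log\|G\|$.
A matrix $G\in SL(2,\Rr)$ is elliptic if and only if $|\im G^+|>|G^-|$. In that case its fixed point $\zeta\in\Hh$ satisfies
\begin{equation}\label{fixed point}
\tanh d(i,\zeta)=\frac{|G^-|}{|\im G^+|}.
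\end{equation}
Indeed, conjugating $R_\varphi$ by $v\mapsto v\cosh\frac\ell2+\bar v\sinh\frac\ell2$ gives $\im G^+=\sin\varphi\cosh\ell$ and $|G^-|=|\sin\varphi|\sinh\ell$.

The following {\it stability of products} will be used several times. Suppose that all products of consecutive terms of a finite sequence $G_j$ have norm at most $2$, and that $\sum\|G_j'-G_j\|\leq\varepsilon\leq1$. Expanding, we see that the corresponding products of the $G_j'$ differ from them by at most $2(e^{2\varepsilon}-1)=O(\varepsilon)$.

\medskip

A {\it system} is a pair $X=(\alpha,V)$ with $\alpha\in\Rr^2$, $V\in C^\infty(\Tt^2,\Rr)$ and $\max|V|<1$. Its transfer matrices are
$$
A(E,x)=\begin{bmatrix}E-V(x)&-1\\1&0\end{bmatrix},\qquad
A_n(E,x)=A(E,x+(n-1)\alpha)\cdots A(E,x).
$$
They grow exponentially if $|E|>3$.
Adding $w$ to $V$ replaces $A$ by $A(\id+wN)$, where $N=\left[\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right]$.
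We often omit $E$ from the notation.

The system is {\it periodic} if $\alpha\in\Qq^2$. If $q$ is the period, its {\it elliptic set} is the open set
$$
U(X)=\{E\colon|\tr A_q(E,x)|<2\text{ for all }x\in\Tt^2\}\subset[-3,3].
$$
For $E\in U(X)$, let $m(E,x)\in\Hh$ be the fixed point of $A_q(E,x)$. It is smooth in $(E,x)$, and $A(x)\cdot m(x)=m(x+\alpha)$.
We measure the size of this invariant section in two ways:
$$
D(E)=\max_{x}d(i,m(E,x)),\qquad
F(E)=\int_{\Tt^2}\cosh d(i,m(E,x))\,dx\geq1.
$$
The aim is to make $D$ large while $F$ stays bounded.

The matrix $B_0=(\im m)^{-1/2}\left[\begin{smallmatrix}\im m&\re m\\0&1\end{smallmatrix}\right]$ sends $i$ to $m$. Hence
\begin{equation}\label{B0}
B_0(x+\alpha)^{-1}A(x)B_0(x)=R_{\varphi_0(x)}.
\end{equation}
The lower left entry is positive, so $\varphi_0(E,x)$ can be taken smooth with values in $(0,\pi)$.
A direct calculation shows that $Z=B_0^{-1}NB_0$ has $Z^+=ip$ and $|Z^-|=p$, where
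$$
p(E,x)=\frac{|m(x)|^2}{2\im m(x)}=\frac1{2\im m(x+\alpha)}.
$$
Since $\cosh d(i,m)=(1+|m|^2)/(2\im m)$, we obtain
\begin{equation}\label{p}
\int_{\Tt^2}p\,dx=\frac F2,\qquad \frac{e^{-D}}2\leq p\leq\frac{e^{D}}2.
\end{equation}
Differentiating (\ref{B0}) and using $A^{-1}\partial_EA=-N$ gives $\partial_E\varphi_0=-p+b-b(\cdot+\alpha)$, where $ib=(B_0^{-1}\partial_EB_0)^+$. Therefore,
\begin{equation}\label{derivative}
\frac{d}{dE}\int_{\Tt^2}\varphi_0(E,x)\,dx=-\frac{F(E)}2.
\end{equation}

The next lemma says that a displacement of the invariant section increases $D$ to first order, but $F$ only to second order.

\begin{lemma}\label{D and F}
Let $X$ and $X_k$ be periodic systems with $\alpha_k\to\alpha$ and $V_k\to V$ uniformly, and let $E$ belong to all their elliptic sets.
Suppose that $d(m,m_k)\leq\ell_k^+\leq1$ on $\Tt^2$, and that $d(m,m_k)\geq\ell_k^-\geq0$ on a set $O_k$ that becomes dense as $k\to\infty$. Then
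$$
F_k(E)\leq F(E)\cosh\ell_k^++o(1).
$$
If $E$ is outside a countable set that depends only on $X$, then also
$$
D_k(E)\geq D(E)+\ell_k^--o(1).
$$
\end{lemma}

\proof
For each fixed $j\geq0$, the invariance of $m_k$ gives
\begin{equation}\label{almost rotation}
m_k(x+jq\alpha_k)=A_q(x)^j\cdot m_k(x)+o(1),
\end{equation}
uniformly in $x$. The map $A_q(x)$ rotates $\Hh$ about $m(x)$ by an angle $\psi(x)$ which stays away from $2\pi\Zz$.
Write $d_0=d(i,m(x))$ and $\ell=d(m(x),m_k(x))$. By the hyperbolic law of cosines,
$$
\cosh d\left(i,A_q(x)^j\cdot m_k(x)\right)=\cosh d_0\cosh\ell-\sinh d_0\sinh\ell\,\cos(\psi_0+j\psi(x)),
$$
with $\psi_0$ independent of $j$. Averaging over $0\leq j<J$ and integrating in $x$, we get $F_k\leq F\cosh\ell_k^++O(1/J)+o(1)$. As $J$ is arbitrary, the first claim follows.

For each $x$, $\tr A_q(\cdot,x)$ is a non-constant polynomial. So, for $E$ outside a countable set, $\psi(x)/\pi$ is irrational at every rational point $x$.
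Given $\varepsilon>0$, choose a rational $\bar x$ with $d(i,m(\bar x))>D-\varepsilon$, and $J$ such that the angles $j\psi(\bar x)$, $0\leq j<J$, are $\varepsilon$-dense. Take $x_k\in O_k$ tending to $\bar x$.
Prolong the geodesic from $i$ to $m(x_k)$ by the length $d(m(x_k),m_k(x_k))$. For large $k$, one of the points $A_q(x_k)^j\cdot m_k(x_k)$, $j<J$, is within $O(\varepsilon)$ of its endpoint.
By (\ref{almost rotation}), $D_k\geq D+\ell_k^--O(\varepsilon)-o(1)$.
\cqd

The energies outside the elliptic set need no renormalisation.

\begin{lemma}\label{closed gaps}
In any periodic system one can perturb $V$, arbitrarily little in $C^\infty$, so that the new system $X$ satisfies $\sup_{n\geq0,\,x}\|A_n(E,x)\|=\infty$ for almost every $E\notin U(X)$.
\end{lemma}

\proof
Call $E$ exceptional if $|\tr A_q(E,\cdot)|\leq2$ everywhere and $A_q(E,x)=\pm\id$ for some $x$.
At any other energy outside the elliptic set, some $A_q(E,x)$ is hyperbolic or parabolic and has unbounded powers. There are no exceptional energies if $q=1$, so let $q\geq2$.

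Let $\mathcal P$ be the space of real trigonometric polynomials of degree at most $n$, with $n$ so large that they take arbitrary values on one orbit of $\alpha$, hence on each orbit.
The pairs $(E,W)\in\Rr\times\mathcal P$ such that $E$ is exceptional for $V+W$ form a closed set.
Fix such a pair and a corresponding $x$. The polynomial $\tr A_q(E,x)$ on $\mathcal P$ has a critical point at $W$, because $\pm\id$ are critical points of the trace on $SL(2,\Rr)$.
If we change the potential by $w_0$ at $x$, by $w_1$ at $x+\alpha$, and nowhere else on the orbit, the trace becomes $\pm(2-w_0w_1)$.
Thus $|\tr A_q(E,x)|>2$ near $W$ in an open cone with vertex $W$.

So, for fixed $E$, the exceptional $W$ form a set with no density points, which is null. By Fubini's theorem, almost every $W$ has a null set of exceptional energies.
\cqd

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{One-step Renormalisation}\label{sec:step}

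When the frequency of a periodic system moves from $\alpha$ to $\alpha+h$, terms that are not rotations appear in (\ref{B0}). On the elliptic set they are far from resonance, and can be eliminated to any order.

\begin{lemma}\label{elimination}
Let $X$ be periodic and $n\geq1$. There are smooth maps $B(E,x,h)\in SL(2,\Rr)$ and $\varphi(E,x,h)\in\Rr$ on $U(X)\times\Tt^2\times\Rr^2$, equal to $B_0$ and $\varphi_0$ at $h=0$, such that
$$
B(E,x+\alpha+h,h)^{-1}A(E,x)B(E,x,h)=R_{\varphi(E,x,h)}+O(|h|^n)
$$
as $h\to0$, uniformly in $x$ and locally uniformly in $E$.
\end{lemma}

\proof
For $n=1$ take $B_0$ and $\varphi_0$. If the claim holds for $n$, the left-hand side is $R_\varphi(\id+W)+O(|h|^{n+1})$, where $W$ is traceless, smooth in $(E,x)$, and a homogeneous polynomial of degree $n$ in $h$.
The term $W^+$ is imaginary and is absorbed in $\varphi$.
Now replace $B$ by $Be^Y$, where $Yv=y\bar v$ and $y$ is homogeneous of degree $n$ in $h$. This removes $W^-$ provided that
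$$
y-\mathcal Ty=-W^-,\qquad\text{where }\ \mathcal Ty(x)=e^{-2i\varphi_0(x)}y(x+\alpha).
$$
The operator $\mathcal T^q$ is multiplication by a smooth function that never equals $1$, since $A_q$ is elliptic. So $y=-(1-\mathcal T^q)^{-1}(1+\mathcal T+\dots+\mathcal T^{q-1})W^-$ is a smooth solution.
\cqd

After the change of scale we will be left with a slowly varying rotation and a weak perturbation of it. Such products are described by the next proposition, proved in Section \ref{sec:passage}. Write $I=[-\frac13,\frac13]$.

\begin{proposition}\label{passage}
For $0<\kappa<1$ there are $c_0,C_0>0$ with the following property.
Let $0<\varepsilon\leq c_0$ and $T\geq\varepsilon^{-3}$. Let $\Omega\in C^2(I,\Rr)$ satisfy $\kappa\leq\Omega'\leq1$ and $|\Omega''|\leq1$.
Let $Z$ be a function on $I$ with values in the real traceless matrices, supported in $[-\frac14,\frac14]$, with $\|Z\|_{C^2}\leq\varepsilon$. Write $Z^+=iz$ and $Z^-=\xi$.
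Let $t_0<\dots<t_J$ be the points of $I$ in a coset of $T^{-1}\Zz$, and put
$$
G_j=R_{\Omega(t_j)}\left(\id+T^{-1/2}Z(t_j)\right),\qquad G=G_J\cdots G_0.
$$
\begin{enumerate}
\item[(a)] Every product of consecutive $G_j$ is within $C_0\varepsilon$ of a rotation. For $G$, the angle can be taken to be $\sum_j\left(\Omega(t_j)+T^{-1/2}z(t_j)\right)$.
\item[(b)] If $\Omega(\bar t\,)\in\pi\Zz$ for some $\bar t\in I$, then $|G^-|\geq|\xi(\bar t\,)|-C_0\varepsilon^{4/3}$.
\end{enumerate}
\end{proposition}

For the rest of this section fix $r\geq2$, $K\geq1$, $\delta>0$, a periodic system $X=(\alpha,V)$, and a compact set $S\subset U(X)$ on which $F\leq K$.
By (\ref{p}), after a translation of $\Tt^2$ the function $p(E)=p(E,0)$ satisfies
\begin{equation}\label{origin}
\int_Sp(E)\,dE\leq3K.
\end{equation}

We also fix three smooth functions, which depend only on $r$. The first, $s$, is $1$-periodic with $s(t)=t$ on $I$.
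The second, $\chi$, is supported in $(-\frac14,\frac14)$, with $0\leq\chi\leq1$ and $\chi(0)=1$.
The third is the derivative $a=\chi^{(\nu)}$ of order $\nu=(r+1)^2+1$.
Choose $a_0>0$ and a closed interval $I_0$ of positive length such that $|a|\geq a_0$ near $I_0$.

\begin{definition}\label{deformation}
The deformation of $X$ at scale $Q$ is $X'=(\alpha',V')$, where $\alpha'$ is given in Section \ref{sec:scale} and
$$
V'(x)=V(x)+\frac{s(Qx_1)}{KP}+w(x),\qquad
w(x)=\frac{\delta}{\sqrt T}\,a(Qx_1)\,\chi(Px_2),
$$
for $x\in[-\frac12,\frac12]^2$.
\end{definition}

Notice that $|\alpha'-\alpha|+\|V'-V\|_{C^r}=O(1/Q)$. We denote by $A'$, $m'$, $D'$ and $F'$ the objects attached to $X'$.

Let $h=\alpha'-\alpha$. As $L$ is a fixed power of $Q$, we can choose $n$ in Lemma \ref{elimination} so that $|h|^n=o(1/L)$. For $E$ near $S$, define
$$
E_x=E-\frac{s(Qx_1)}{KP},\qquad\tilde B(x)=B(E_x,x,h),\qquad\tilde\varphi(x)=\varphi(E_x,x,h),
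$$
and the two angles
$$
\theta(E)=P\int_{\Tt^2}\varphi(E,x,h)\,dx,\qquad\Theta(E)=L\int_{\Tt^2}\tilde\varphi(x)\,dx.
$$
By (\ref{derivative}), as $Q\to\infty$,
\begin{equation}\label{speeds}
\frac1P\frac{d\theta}{dE}\to-\frac F2\quad\text{and}\quad\frac1L\frac{d\Theta}{dE}\to-\frac F2,\quad\text{uniformly near }S.
\end{equation}
We say that $E$ is {\it swept} if $\theta(E)+F(E)t/(2K)\in\pi\Zz$ for some $t\in I_0$.

\begin{proposition}\label{one step}
There are $c_1,C_1>0$, depending only on $r$ and $K$, such that the following holds for large $Q$. Put
$$
\eta(E)=C_1\delta\,p(E),\qquad S'=\{E\in S\colon|\sin\Theta(E)|\geq10\eta(E)\}.
$$
Then $S'\subset U(X')$ and, for $E\in S'$,
\begin{equation}\label{upper}
d(m,m')\leq\frac{5\eta}{|\sin\Theta|}\leq\frac12\quad\text{on }\Tt^2.
\end{equation}
If in addition $E$ is swept, then
\begin{equation}\label{lower}
d(m,m')\geq\frac{c_1\eta}{|\sin\Theta|}-3\eta\quad\text{on the $\alpha'$-orbit of }0.
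\end{equation}
\end{proposition}

\proof
The error terms below refer to $Q\to\infty$, and are uniform in $E\in S$ and in the orbit considered. Since $p$ has a positive minimum on $S$, a term $o(1)$ is eventually smaller than any fixed multiple of $\delta p$.

We have $A'(E,x)=A(E_x,x)(\id+w(x)N)$. As $Q\alpha_1'\equiv1/(PT)$ modulo $1$,
$$
E_{x+\alpha'}-E_x=O(P^{-2}T^{-1})=o(1/L).
$$
So, with $\tilde N=\tilde B^{-1}N\tilde B$, Lemma \ref{elimination} gives
\begin{equation}\label{model}
\tilde A(x):=\tilde B(x+\alpha')^{-1}A'(x)\tilde B(x)=R_{\tilde\varphi(x)}\left(\id+w(x)\tilde N(x)\right)+o(1/L).
\end{equation}

By Lemma \ref{lattice}(b), each orbit has a point $x^\circ=(t_0/Q,y)$ in the band with $-\frac13\leq t_0<-\frac13+\frac1T$.
During one period starting at $x^\circ$, the function $w$ can be non-zero only at the times $jP$ with $t_j=t_0+j/T\in I$.
Ignore for the moment the error in (\ref{model}). The product over the period is then the matrix $G$ of Proposition \ref{passage} followed by a rotation, for the data
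$$
\Omega(t)=\sum_{l=0}^{P-1}\tilde\varphi\left((t/Q,y)+l\alpha'\right),\qquad
Z(t)=\delta\,a(t)\,\chi(Py)\,\tilde N(t/Q,y).
$$
We now find the limits of these data.

The $l$-th term of $\Omega(t)$ is $f_l(t+l/(PT))$, where
$$
f_l(t)=\varphi\left(E-\frac{s(t)}{KP},\,(t/Q,y)+l\bar\alpha,\,h\right).
$$
The $f_l$ are uniformly bounded in $C^3$, so $\Omega=\sum f_l+O(P/T)$ in $C^2(I)$.
By (\ref{orbit sum}), Lemma \ref{lattice}(a) and the smoothness of $\varphi$, we have $\sum_{l<P}\varphi(E,x+l\bar\alpha,h)=\theta(E)+o(1)$ in $C^2$ with respect to $(E,x)$.
Hence $\Omega(t)=\theta(E-t/(KP))+o(1)$. The function $\theta/P$ is bounded in $C^2$, and (\ref{speeds}) yields
\begin{equation}\label{Omega}
\Omega(t)=\theta(E)+\frac{F(E)}{2K}\,t+o(1)\quad\text{in }C^2(I).
\end{equation}
Thus $\Omega$ satisfies the hypotheses of Proposition \ref{passage} with $\kappa=1/(3K)$.

On $I$, the matrix $\tilde N(t/Q,y)$ depends on $t$ only through $t/(KP)$ and $t/Q$. It tends to the value of $B_0^{-1}NB_0$ at $(E,0)$, and its $j$-th derivative in $t$ is $O(Q^{-j})$. Therefore, for a constant $C_2$ depending only on $r$,
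\begin{equation}\label{Z}
\|Z\|_{C^2}\leq\varepsilon:=C_2\delta p,\qquad|\xi(t)|=\delta\,|a(t)|\,\chi(Py)\,(p+o(1)).
\end{equation}
Integrating by parts $\nu$ times gives $\int_Iz=O(Q^{-\nu})$. Since $\sqrt T=Q^{\nu-1}$,
\begin{equation}\label{mean z}
T^{-1/2}\sum_jz(t_j)=\sqrt T\int_Iz+O(T^{-1/2})=o(1).
\end{equation}
Finally, $\|\tilde\varphi\|_{C^j}=O(Q^j)$ for each $j$. By (\ref{orbit sum}) and Lemma \ref{lattice}(c), with $j$ large,
\begin{equation}\label{total angle}
\sum_{l=0}^{L-1}\tilde\varphi(x^\circ+l\alpha')=\Theta(E)+O(LQ^jP^{2-j})=\Theta(E)+o(1).
\end{equation}

Let $E\in S'$. Then $\eta\leq1/10$, so $\varepsilon\leq C_2/(10C_1)$. We take $C_1\geq2C_0C_2$ so large that this implies $\varepsilon\leq c_0$ and $C_0\varepsilon^{4/3}\leq a_0\delta p/4$.
For large $Q$ we also have $T\geq\varepsilon^{-3}$, and Proposition \ref{passage} applies. By the stability of products, the errors in (\ref{model}) contribute $o(1)$ over a period.
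In view of (\ref{mean z}) and (\ref{total angle}), the products of $\tilde A$ along the orbit satisfy
\begin{equation}\label{monodromy}
\|\tilde A_L(x^\circ)-R_\Theta\|\leq\eta,\qquad\|\tilde A_l(x^\circ)\|\leq1+\eta,\quad0\leq l\leq L.
\end{equation}
As $|\sin\Theta|\geq10\eta$, the matrix $\tilde A_L(x^\circ)$ is elliptic. This holds on every orbit, so $E\in U(X')$.
By (\ref{fixed point}), the distance $\ell$ from $i$ to the fixed point of $\tilde A_L(x^\circ)$ is at most $2\eta/|\sin\Theta|$.
Each $\tilde A_l(x^\circ)$ moves $i$ by at most $2\eta$, and $\tilde B\cdot i=m+o(1)$. So
$$
|d(m,m')-\ell|\leq3\eta\quad\text{on the whole orbit},
$$
which proves (\ref{upper}).

Suppose now that $E$ is swept, and consider the orbit of $0$, for which $y=0$. By (\ref{Omega}), there is $\bar t$ at distance $o(1)$ from $I_0$ with $\Omega(\bar t\,)\in\pi\Zz$.
Proposition \ref{passage}(b) and (\ref{Z}) give $|\tilde A_L(x^\circ)^-|\geq a_0\delta p/2$.
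By (\ref{fixed point}) and (\ref{monodromy}), $\ell\geq a_0\delta p/(4|\sin\Theta|)$. This proves (\ref{lower}) with $c_1=a_0/(4C_1)$.
\cqd

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Growth of the Invariant Section}\label{sec:growth}

We now integrate these estimates over the energy. Lebesgue measure is denoted by $|\cdot|$. It is essential that the constants below do not depend on $X$.

\begin{proposition}\label{gain}
Given $r\geq2$ and $K,M\geq1$, there are $c,C,\delta_0>0$ with the following property.
Let $0<\delta<\delta_0$, let $X$ be periodic, and let $S\subset U(X)$ be compact with $F\leq K$ on $S$. Put $S_M=\{E\in S\colon D(E)\leq M\}$. Then, for large $Q$,
\begin{equation}\label{loss}
|S\setminus S'|\leq C\delta,\qquad\int_{S'}(F'-F)_+\,dE\leq C\delta,
\end{equation}
\begin{equation}\label{progress}
\int_{S'}(M+1-D')_+\,dE\leq\int_S(M+1-D)_+\,dE-c\,|S_M|\,\delta\log\frac1\delta+\delta.
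\end{equation}
\end{proposition}

\proof
We first show that $(\theta,\Theta)$ becomes equidistributed. For $(k,l)\in\Zz^2\setminus\{0\}$ let $f=2(k\theta+l\Theta)$. Put $n_Q=lL$ if $l\neq0$, and $n_Q=kP$ otherwise.
If $g$ is smooth and supported near $S$, then (\ref{speeds}) and an integration by parts give
$$
\int gFe^{if}\,dE=-\frac1{n_Q}\int g\,\frac{df}{dE}\,e^{if}\,dE+o(1)=o(1).
$$
The functions $gF$ are dense in $L^1$ of a neighbourhood of $S$. So the image of Lebesgue measure on $S$ under $E\mapsto(E,\theta,\Theta)$ converges weakly to its product with the Haar probability of $(\Rr/\pi\Zz)^2$. The same is true on $S_M$.
The functions of $(E,\theta,\Theta)$ integrated below are bounded, and continuous almost everywhere for the limit measure. In the limit we may therefore average them over $\theta$ and $\Theta$.

The probability that $|\sin\Theta|<10\eta$ is at most $10\eta$. With (\ref{origin}), this gives the first bound in (\ref{loss}).

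By (\ref{upper}) and Lemma \ref{D and F}, for each $E$,
$$
\mathbf 1_{S'}\,(F'-F)_+\leq\mathbf 1_{S'}\,\frac{25K\eta^2}{\sin^2\Theta}+o(1).
$$
The error is bounded, so its integral tends to zero. The average of $\eta^2/\sin^2\Theta$, restricted to $|\sin\Theta|\geq10\eta$, is at most $\eta$. This gives the second bound in (\ref{loss}).

Let $\Delta(E)$ be the positive part of the right-hand side of (\ref{lower}) if $E\in S'$ is swept, and zero otherwise. By (\ref{upper}) and (\ref{lower}), $\Delta\leq\frac12$.
Lemma \ref{D and F}, applied to the orbit of $0$, shows that $\mathbf 1_{S'}(D+\Delta-D')_+\to0$ almost everywhere, and this function is bounded by $1$. Hence
$$
\int_{S'}(M+1-D')_+\,dE\leq\int_S(M+1-D)_+\,dE-\int_{S_M}\Delta\,dE+o(1).
$$
Since $F\geq1$, the probability of being swept is at least $|I_0|/(2\pi K)$. So the average of $\Delta$ is at least
$$
\frac{|I_0|}{2\pi K}\left(\frac{2c_1}\pi\,\eta\log\frac1{10\eta}-3\eta\right).
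$$
On $S_M$, the ratio $\eta/\delta$ lies between $C_1e^{-M}/2$ and $C_1e^M/2$, by (\ref{p}). The last expression is then at least $c\,\delta\log(1/\delta)$ for small $\delta$.
\cqd

The gain in (\ref{progress}) exceeds the loss in (\ref{loss}) by a logarithm. Repeating the step turns this into the following statement.

\begin{proposition}\label{iteration}
Let $X$ be periodic, $S\subset U(X)$ compact, $r\geq2$, $M\geq1$ and $\varepsilon>0$.
Every neighbourhood of $X$ in $\Rr^2\times C^r$ contains a periodic system $X^*$, with no resonance of size $|k|\leq M$, for which there is a compact set $S^*\subset S\cap U(X^*)$ with
$$
|S\setminus S^*|\leq3\varepsilon\quad\text{and}\quad D^*\geq M\text{ on }S^*.
$$
\end{proposition}

\proof
Let $K=1+\max_SF$ and take $c,C,\delta_0$ from Proposition \ref{gain}. For a small $\delta<\delta_0$, let $n$ be the integer part of $\varepsilon/(C\delta)$.
Starting from $X_0=X$ and $S_0=S$, apply that proposition $n$ times, putting
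$$
X_{j+1}=X_j',\qquad S_{j+1}=\{E\in S_j'\colon F_{j+1}(E)\leq K\}.
$$
Each time we choose $Q$ so large that $X_{j+1}$ is in the interior of the given neighbourhood and $P>M$. The claim on resonances then holds for $X_{j+1}$, by Lemma \ref{lattice}(c).

The sets $S_j\setminus S_j'$ have total measure at most $nC\delta\leq\varepsilon$.
An energy in $S_j'\setminus S_{j+1}$ satisfies $\sum_{l\leq j}(F_{l+1}-F_l)_+>1$. By (\ref{loss}), such energies also have total measure at most $\varepsilon$. So $|S\setminus S_j|\leq2\varepsilon$ for all $j\leq n$.

Suppose that $|\{E\in S_j\colon D_j\leq M\}|>\varepsilon$ for every $1\leq j<n$. Summing (\ref{progress}), we find
$$
(n-1)\,\delta\left(c\,\varepsilon\log\frac1\delta-1\right)\leq6(M+1).
$$
This is false for small $\delta$, because $(n-1)\delta\to\varepsilon/C$.
Take a $j$ for which the supposition fails, and put $X^*=X_j$ and $S^*=\{E\in S_j\colon D_j\geq M\}$.
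\cqd

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Limit Operators}\label{sec:limit}

If $\alpha$ has no resonances, the translation is minimal and the Lyapunov exponent is
$$
\gamma(E)=\inf_{n\geq1}\frac1n\int_{\Tt^2}\log\|A_n(E,x)\|\,dx.
$$
Let $\mathcal Z=\{E\colon\gamma(E)=0\}$. We use two published facts.
First, $\mathcal Z$ is an essential support of the absolutely continuous spectrum of $H_x$. This holds for almost every $x$ by Kotani theory \cite{Kotani,Simon}, and for every $x$ by Last and Simon \cite{LS}.
Second, for almost every $E\in\mathcal Z$ there is a measurable $m\colon\Tt^2\to\Hh$ with $A(E,x)\cdot m(x)=m(x+\alpha)$ almost everywhere (\cite{Kotani,Simon}; see also \cite{AK}).

\begin{theorem}\label{main}
Let $r\geq2$ and $0<\varepsilon<1$. There exist $\alpha\in\Rr^2$, with $1,\alpha_1,\alpha_2$ rationally independent, and $V\in C^\infty(\Tt^2,\Rr)$, with $\|V\|_{C^r}<\varepsilon$, such that:
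\begin{enumerate}
\item[(a)] $|\mathcal Z\cap[-2,2]|>4-\varepsilon$. In particular, every $H_x$ has absolutely continuous spectrum.
\item[(b)] For almost every $E\in\Rr$ and every $x\in\Tt^2$, $\sup_{n\geq0}\|A_n(E,x)\|=\infty$.
\item[(c)] For almost every $(E,x)\in\mathcal Z\times\Tt^2$, each non-zero solution of $H_xu=Eu$ is unbounded on both half-lines.
\end{enumerate}
\end{theorem}

The proof is given in Section \ref{sec:proof}.
By adding variables on which $V$ does not depend, one obtains counterexamples on $\Tt^d$ for all $d\geq2$.
Together with \cite{AF}, this shows that the Schr\"odinger conjecture holds for all smooth quasi-periodic potentials with $d$ frequencies if and only if $d=1$.

For one frequency, at almost every energy the cocycle either has a positive Lyapunov exponent or is smoothly conjugate to a cocycle of rotations \cite{AK,AFK,AF}.
This dichotomy also fails for two frequencies. By (b), at almost every $E\in\mathcal Z$ there is not even a bounded measurable conjugacy to rotations, although Kotani theory provides a square integrable one.

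The construction uses very well approximable frequencies and functions of compact support.
For $d\geq2$ it does not decide the conjecture within the class of analytic potentials, nor for large potentials with a diophantine frequency.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Passage through a Resonance}\label{sec:passage}

This section proves Proposition \ref{passage}. The implied constants depend only on $\kappa$, and $c_0$ is small.
Put $\sigma=\Omega+T^{-1/2}z$, $\sigma_j=\sigma(t_j)$ and $g_j=T^{-1/2}\xi(t_j)$. Up to an error $O(\varepsilon^2/T)$,
\begin{equation}\label{Gj}
G_jv=e^{i\sigma_j}(v+g_j\bar v).
\end{equation}
These errors add up to $O(\varepsilon^2)$. By the stability of products, it is enough to treat the maps (\ref{Gj}).

We have $\kappa/2\leq\sigma'\leq2$ and $|\sigma''|\leq2$. So $\sigma$ varies by less than $\pi/2$ on $I$, and there is at most one $t_*\in I$ with $\sigma(t_*)\in\pi\Zz$. Assume for now that there is one. Then
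\begin{equation}\label{cot}
\cot\sigma(t)=\frac1{\sigma'(t_*)(t-t_*)}+O(1).
\end{equation}
Write $n_j=T(t_j-t_*)$, and let $1\leq\lambda\leq\varepsilon^{-1/3}$. We call the index $j$ {\it resonant} if $|n_j|<\lambda\sqrt T$.

\subsection{Elimination of the Far from Resonance Terms}

Define
$$
y_j=\frac{g_j}2\,(i\cot\sigma_j-1),\qquad Y_jv=v+y_j\bar v,\qquad\mu_j=-\frac{|g_j|^2}2\cot\sigma_j,
$$
with $y_{J+1}=0$. Since $e^{i\sigma_j}(y_j+g_j)=e^{-i\sigma_j}y_j$,
$$
G_jY_jv=e^{i\sigma_j}\left(1+i\mu_j-\tfrac12|g_j|^2\right)v+e^{-i\sigma_j}y_j\bar v.
$$
This differs from $Y_jR_{\sigma_j+\mu_j}$ by $O(|g_j|^2+\mu_j^2+|y_j\mu_j|)$. For non-resonant $j$, (\ref{cot}) gives
$$
y_j=O\left(\frac{\varepsilon\sqrt T}{|n_j|}\right),\qquad
y_{j+1}-y_j=O\left(\frac{\varepsilon\sqrt T}{n_j^2}\right),\qquad
\mu_j=O\left(\frac{\varepsilon^2}{|n_j|}\right).
$$
Hence $Y_j$ and $Y_{j+1}$ are $\id+O(\varepsilon/\lambda)$, and
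$$
Y_{j+1}^{-1}G_jY_j=R_{\sigma_j+\mu_j}+O\left(\frac{\varepsilon\sqrt T}{n_j^2}+\frac{\varepsilon^2}T\right).
$$
The sum of these errors is $O(\varepsilon/\lambda)$. Thus, if all the indices from $k$ to $l$ are non-resonant,
\begin{equation}\label{outer}
G_l\cdots G_k=R_{\sum_{j=k}^l(\sigma_j+\mu_j)}+O(\varepsilon/\lambda).
\end{equation}

On each side of $t_*$ the sum of the $\mu_j$ may be of order $\varepsilon^2\log T$, but the two sides cancel. Take $\lambda=1$. By (\ref{cot}),
$$
\mu_j=-\frac{|\xi(t_*)|^2}{2\sigma'(t_*)\,n_j}+O\left(\frac{\varepsilon^2}T\right).
$$
If $\xi(t_*)\neq0$, then $t_*$ is at distance at least $1/12$ from the ends of $I$. The sums of $1/n_j$ over the non-resonant indices on the two sides are then $\pm\frac12\log T+O(1)$.
In all cases, the sum of $\mu_j$ over the non-resonant indices is $O(\varepsilon^2)$.

For $\lambda=1$ the sum of $|g_j|$ over the resonant indices is $O(\varepsilon)$, so any product of consecutive resonant factors is $R_{\sum\sigma_j}+O(\varepsilon)$. Together with (\ref{outer}), this proves (a).

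If $t_*$ does not exist, then $\sigma$ stays at distance at least $\kappa/24$ from $\pi\Zz$ on $[-\frac14,\frac14]$. The same conjugation applies to all indices, now with $y_j=O(\varepsilon T^{-1/2})$, $y_{j+1}-y_j=O(\varepsilon T^{-3/2})$ and $\mu_j=O(\varepsilon^2/T)$. So (a) holds in this case too.

\subsection{The Resonant Terms}

To prove (b) we may assume that $|\bar t\,|\leq\frac14$. Then $t_*$ exists, $t_*-\bar t=O(\varepsilon T^{-1/2})$, and $\xi(t_*)=\xi(\bar t\,)+O(\varepsilon^2)$.
Take $\lambda=\varepsilon^{-1/3}$. As $T\geq\lambda^9$, the resonant interval is inside $I$.
The sum of $|g_j|$ over it is $O(\lambda\varepsilon)$. Expanding the product of the resonant factors to first order, and using (\ref{outer}) on both sides, we get
$$
|G^-|=\Big|\sum_{j\text{ resonant}}g_je^{-2i\Phi_j}\Big|+O(\lambda^2\varepsilon^2+\varepsilon/\lambda),\qquad\Phi_j=\sum_{l<j}\sigma_l.
$$
Use the rescaled variable $u_j=n_j/\sqrt T\in(-\lambda,\lambda)$. Modulo $\pi$, we have $\sigma_j=\sigma'(t_*)u_j/\sqrt T+O(\lambda^2/T)$. Therefore, modulo $2\pi$ and up to a constant independent of $j$,
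$$
2\Phi_j=\sigma'(t_*)\,u_j^2+O(\lambda^3/\sqrt T).
$$
The sum is thus a Riemann sum of mesh $T^{-1/2}$ for a Fresnel integral. Its modulus is
$$
|\xi(t_*)|\left|\int_{-\lambda}^\lambda e^{-i\sigma'(t_*)u^2}du\right|+O\left(\frac{\varepsilon\lambda^3}{\sqrt T}\right)
=|\xi(t_*)|\sqrt{\frac\pi{\sigma'(t_*)}}+O(\varepsilon/\lambda).
$$
Since $\sigma'(t_*)\leq2<\pi$ and $\lambda^2\varepsilon^2=\varepsilon/\lambda=\varepsilon^{4/3}$, (b) follows.
\cqd

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Unboundedness Result}\label{sec:proof}

It remains to prove Theorem \ref{main}.
We construct periodic systems $X_n$, decreasing compact sets $\Lambda_n\subset U(X_n)$, and nested sets of systems $\mathcal B_n$.
Each $\mathcal B_n$ is a closed ball around $X_n$, of positive radius at most $2^{-n}$, for the norm $|\alpha|+\|V\|_{C^{r+n}}$.
For $n\geq1$ we require that $|\Lambda_{n-1}\setminus\Lambda_n|<2^{-n-1}\varepsilon$. We also require an integer $k_n\geq1$ and a compact set $\Gamma_n\subset[-3,3]$, with $|\Gamma_n|>6-2^{-n}$, such that every system in $\mathcal B_n$ satisfies:
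\begin{enumerate}
\item[(i)] there is no resonance with $|k|\leq n$;
\item[(ii)] $\sup_{l\geq0,\,x}\|A_l(E,x)\|>n$ for all $E\in\Gamma_n$;
\item[(iii)] $\|A_{k_n}(E,x)\|<e^{k_n/n}$ for all $E\in\Lambda_n$ and $x\in\Tt^2$.
\end{enumerate}
By compactness these conditions are open in $\Rr^2\times C^0$. So it is enough to verify them at $X_n$, with $X_n$ in the interior of $\mathcal B_{n-1}$.

Start from $X_0=(0,0)$, whose elliptic set is $(-2,2)$. Let $\Lambda_0$ be a compact subset of it of measure $4-\varepsilon/2$, and let $\mathcal B_0$ have radius $\varepsilon/2$.

Given $X_{n-1}$, perturb its potential according to Lemma \ref{closed gaps}. If the perturbation is small, the new system $X$ is in the interior of $\mathcal B_{n-1}$ and $\Lambda_{n-1}\subset U(X)$.
Choose a compact set $S$ with $\Lambda_{n-1}\subset S\subset U(X)$, and a compact set $\Gamma\subset[-3,3]\setminus U(X)$ of energies with unbounded transfer matrices, such that $|S|+|\Gamma|>6-2^{-n-1}$.
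The inequality in (ii) holds on $\Gamma$ for all systems near $X$.
Within such a neighbourhood, Proposition \ref{iteration} with $M=n$ gives a system $X_n$ satisfying (i), and a set $S^*$ with $|S\setminus S^*|<2^{-n-1}\varepsilon$. Put
$$
\Lambda_n=\Lambda_{n-1}\cap S^*,\qquad\Gamma_n=\Gamma\cup S^*.
$$

We check (ii) for $X_n$ at $E\in S^*$. Take $x$ with $d(i,m(E,x))=D\geq n$. If $q$ is the period of $X_n$, some positive power $G$ of $A_q(E,x)$ rotates $\Hh$ about $m(E,x)$ by an angle with non-positive cosine. By the law of cosines,
$$
\|G\|^2\geq\cosh d(i,G\cdot i)\geq\cosh^2D>n^2.
$$
By (\ref{B0}), the transfer matrices of $X_n$ are uniformly bounded on $\Lambda_n\times\Tt^2$. So (iii) holds for a large $k_n$, and the induction is complete.

\medskip

The systems $X_n$ converge in $\Rr^2\times C^\infty$ to a system $(\alpha,V)$ that belongs to every $\mathcal B_n$.
By (i), $\alpha$ has no resonances. By (iii), $\gamma=0$ on $\bigcap\Lambda_n$, a set of measure greater than $4-\varepsilon$. This is (a).

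Almost every $E\in[-3,3]$ belongs to all but finitely many $\Gamma_n$. So $\sup_{l,x}\|A_l(E,x)\|=\infty$ for almost every $E\in\Rr$.
If the matrices $A_l(E,x)$, $l\geq0$, were bounded by $C$ at one point $x$, they would be bounded by $C^2$ on its forward orbit, and hence on all of $\Tt^2$. This proves (b). The same argument applies to the negative half-line.

\medskip

We prove (c) for the positive half-line; the other case is identical. It is enough to consider real solutions.
The pairs $(E,x)$ with a non-zero bounded solution form an $F_\sigma$ set. By ergodicity, each of its sections at fixed $E$ has measure $0$ or $1$.
Let $\mathcal Z'$ be the set of $E\in\mathcal Z$ for which that measure is $1$. We must show that $|\mathcal Z'|=0$.

For almost every $E\in\mathcal Z'$, (b) implies that the initial data of the bounded solutions form exactly one line, for almost every $x$. This field of lines is measurable and invariant.
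We also have Kotani's invariant section $m$. Choose a measurable $B(x)\in SL(2,\Rr)$ that sends $i$ to $m(x)$ and the horizontal axis to that line. A rotation that preserves a line is $\pm\id$, so
$$
A_n(E,x)=\pm B(x+n\alpha)B(x)^{-1}.
$$
Take $n\to\infty$ along a sequence with $n\alpha\to0$ in $\Tt^2$. The distance from $A_n(E,\cdot)$ to $\{\pm\id\}$ then tends to zero in measure.
The first column of $A_n$ is $(u(n),u(n-1))$, where $u$ is the solution with $u(0)=1$ and $u(-1)=0$. Hence, along this sequence,
\begin{equation}\label{ratio}
|u(n)/u(n-1)|\to\infty\quad\text{in measure on }\mathcal Z'\times\Tt^2.
\end{equation}

On the other hand, $u(j)$ is the characteristic polynomial of the restriction of $H_x$ to $\{0,\dots,j-1\}$. By Cramer's rule, $u(n-2)/u(n-1)$ is a diagonal entry of the resolvent of a symmetric matrix.
It therefore has the form $\sum_jb_j/(E-E_j)$, with $b_j\geq0$ and $\sum b_j=1$. By Boole's identity, such a function exceeds $\tau>0$ in modulus on a set of measure $2/\tau$.
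For $E\in[-3,3]$ outside this set,
$$
\left|\frac{u(n)}{u(n-1)}\right|=\left|E-V(x+(n-1)\alpha)-\frac{u(n-2)}{u(n-1)}\right|\leq4+\tau.
$$
This holds for all $x$ and $n\geq2$. Comparing with (\ref{ratio}), we get $|\mathcal Z'|\leq2/\tau$ for every $\tau$. So $|\mathcal Z'|=0$, and Theorem \ref{main} is proved.
\cqd

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
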